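\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpb}{\overline{\mathbb{CP}^2}}
\newcommand{\B}{\mathfrak B}
\newcommand{\F}{\mathfrak F}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\spt}{\mathbf t}

\begin{document}

\title{Exotic smooth structures not related by surgery on a link of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find homeomorphic, simply connected smooth 4--manifolds which cannot be turned into each other by surgery along any collection of disjoint tori.
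\end{abstract}

\maketitle

\section{Introduction}

Any two closed oriented 3--manifolds differ by surgery along a link. The corresponding operation in dimension four removes the neighborhoods of disjoint tori of square zero and glues them back by arbitrary diffeomorphisms. It is the most productive source of exotic smooth structures. The Dolgachev surfaces arise in this way, and so do the knot surgery manifolds of Fintushel and Stern \cite{FSknot}. The exotic copies of $\cp\#7\cpb$ and $\cp\#6\cpb$ of Park \cite{P} and Stipsicz--Szab\'o \cite{SS} were found by rational blow-down, but exotic structures on these and on smaller manifolds were later obtained by torus surgery \cite{FPS,AP,FSpin}. (See \cite{Ba} for limits of some particular constructions of this kind.)

Stern asked whether any two homeomorphic simply connected 4--manifolds are related by a sequence of torus surgeries \cite[Problem~12]{St}. Baykur and Sunukjian \cite{BS} showed that they are. Following Iwase \cite{I}, they also obtained every simply connected 4--manifold by surgery on a single link of tori in a connected sum of copies of $\cp$, $\cpb$ and $S^1\times S^3$. In a sequence of surgeries, however, later tori may cross earlier ones, and general position does not separate surfaces in a 4--manifold. This leaves the question of whether an exotic pair is always related by surgery on one torus, or at least on one link of tori. We show that the answer is negative.

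\begin{thm}\label{t:main}
Consider $\cp\#n\cpb$ with $n\geq 9$, or $3\cp\#n\cpb$ with $n\geq 20$. There are two symplectic 4--manifolds homeomorphic to it such that no surgery along a link of tori in one of them produces the other.
\end{thm}

No restriction is placed on the number of tori, their knotting, their homology classes or the gluing maps. For $\cp\#9\cpb$ one can take the knot surgery on the rational elliptic surface along the $(2,21)$ torus knot, and the three-fold blow-up of the manifold of \cite{SS}.

The proof has two parts. The Seiberg--Witten invariants depend linearly on each surgery coefficient \cite{MMS}. So if two manifolds share a link complement, a generic filling of that complement carries the basic classes of both. We then show that this is impossible, because every class in the convex hull of the basic classes has square at most $5b_2^++4$ (Theorem~\ref{t:bound}). The maximum of the intersection form on such a convex hull was studied by LeBrun \cite{LB}, who bounded it in terms of the curvature of a metric. We need a bound depending on the homotopy type only, and the generic filling need not be symplectic. The bound comes from a $U(2)$ monopole equation with two spinors.

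\begin{cor}\label{c:disjoint}
There are two links of null-homologous tori in $\cp\#9\cpb$ such that no diffeomorphism takes the first into the complement of the second.
\end{cor}

Section~\ref{s:top} describes the examples, and Section~\ref{s:sw} derives Theorem~\ref{t:main} from the bound. In Section~\ref{s:hull} the bound is reduced to an inequality for pairs of basic classes, which is proved in Section~\ref{s:app}.

Our argument does not decide the question for $\cp\#n\cpb$ with $n\leq8$, and one member of each of our pairs is a blow-up. It also leaves open whether a \emph{sequence} of surgeries on null-homologous tori always suffices.

\section{The topological constructions}\label{s:top}

\subsection{Surgery along links of tori}
A \emph{link of tori} is a finite union of disjoint, smoothly embedded tori with trivial normal bundles. Its exterior $M$ is bounded by 3--tori $\partial_1M,\dots,\partial_sM$. A \emph{slope} on a 3--torus is a primitive class in its first homology. For slopes $\gamma=(\gamma_1,\dots,\gamma_s)$ the \emph{filling} $M(\gamma)$ is obtained by attaching copies of $T^2\times D^2$ with $\partial D^2$ going to $\gamma_i$. Two manifolds are related by surgery along a link of tori exactly when they are fillings of the same $M$.

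All fillings have the Euler characteristic $\chi$ and the signature $\sigma$ of $M$. Hence they also have the same $b_2^+-b_1$ and the same
\[
c=2\chi+3\sigma .
\]
Let $H$ be the image of $H^2(M,\partial M;\Q)$ in $H^2(M;\Q)$, with its nondegenerate intersection form.

\begin{lem}\label{l:H}
Let $X$ be a filling of $M$, and let $I\subset H^2(X;\Q)$ be spanned by the Poincar\'e duals of the core tori. Restriction induces an isometry $I^\perp/I\to H$. In particular $b^+(H)=b_2^+(X)-\dim I$. A class lies in $I^\perp$ if and only if it vanishes on $\partial M$.
\end{lem}

\begin{proof}
The kernel of the restriction to $M$ is $I$. The space $I^\perp$ consists of the classes vanishing on the neighborhoods of the tori, so it is the image of $H^2(M,\partial M;\Q)$, and products can be computed there. For the last statement, $H^2(T^2\times D^2)$ injects into $H^2(T^3)$.
\end{proof}

We write $\bar K\in H$ for the image of $K\in I^\perp$.

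\begin{lem}\label{l:slope}
Suppose that $\partial N=T^3$ and $H_1(N(\alpha);\Z)=0$. Given finitely many nonzero linear functions on $H_1(\partial N)$, there is a slope $\gamma$ on which none of them vanishes and for which $H_1(N(\gamma);\Z)=0$.
\end{lem}

\begin{proof}
We have $H_1(N(\gamma))=H_1(N)/\langle\gamma\rangle$, so $H_1(N)$ is cyclic and generated by $\alpha$. If it is infinite, let $\Lambda$ be the kernel of $H_1(\partial N)\to H_1(N)$. If it has order $m$, let $\Lambda$ be $m$ times a complement of $\Z\alpha$. Every element of $\alpha+\Lambda$ is primitive and generates $H_1(N)$. These elements form a lattice in an affine plane missing the origin, and finitely many planes through the origin cannot cover it.
\end{proof}

\subsection{Exotic rational surfaces}
Let $J$ be the $(2,2g+1)$ torus knot. Its symmetrized Alexander polynomial is
\[
\Delta(t)=t^g-t^{g-1}+t^{g-2}-\dots+t^{-g}.
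\]
Let $E(1)_J$ be the knot surgery on the rational elliptic surface along a regular fiber $F$. It is symplectic and homeomorphic to $\cp\#9\cpb$ \cite{FSknot}.

Let $W$ be any smooth manifold homeomorphic to $\cp\#m\cpb$, $m\leq8$, whose small perturbation Seiberg--Witten invariant is nonzero on a class $K_W$ with $K_W^2=9-m$. The symplectic manifold constructed in \cite{SS} is an example with $m=6$.

\begin{defn}\label{d:X}
For $n\geq9$ and $g\geq10$ put
\[
X_1=E(1)_J\#(n-9)\cpb,\qquad X_2=W\#(n-m)\cpb .
\]
\end{defn}

Both manifolds are homeomorphic to $\cp\#n\cpb$.

\subsection{Examples with $b_2^+=3$}
The $K3$ surface contains three disjoint nuclei \cite{GM}. Their fibers $T_1,T_2,T_3$ are linearly independent in homology and can be made symplectic simultaneously. Knot surgery with $J$ along all three gives a symplectic manifold $K3_J$ homeomorphic to $K3$ \cite{FSknot}. Let $S$ be a minimal surface of general type with $p_g=K_S^2=1$. Such surfaces are simply connected \cite{C}, and have $b_2^+=3$ and $b_2^-=18$.

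\begin{defn}\label{d:Y}
For $n\geq20$ and $g\geq19$ put
\[
Y_1=K3_J\#(n-19)\cpb,\qquad Y_2=S\#(n-18)\cpb .
\]
\end{defn}

Their intersection forms are odd, so by Freedman's theorem \cite{Fr} both are homeomorphic to $3\cp\#n\cpb$.

\section{Seiberg--Witten invariants}\label{s:sw}

Let $X$ be a closed oriented 4--manifold with $H_1(X;\Z)=0$ and $b_2^+\geq1$. Its spin$^c$ structures correspond to the characteristic classes $K\in H^2(X;\Z)$, and the moduli space for $K$ has dimension
\[
d(K)=\tfrac14(K^2-c).
\]
The space of irreducible configurations has the weak homotopy type of $\mathbb{CP}^\infty$. The fundamental class of the moduli space is $SW_X(K)$ times a generator of $H_{d(K)}(\mathbb{CP}^\infty)$.

If $b_2^+=1$ there are two chambers for each $K$. We call one component of $\{x: x^2>0\}$ \emph{forward} and the other \emph{backward}, and use the same words for the null vectors on their boundaries. Let $\omega$ be the forward harmonic self-dual form of a metric. Throughout the paper $SW_X(K)$ is computed in the chamber which contains the small perturbations when $K\cdot[\omega]<0$. With the appropriate sign, this is the chamber of all sufficiently large multiples of $\omega$. If $b_2^-\leq9$ and $K$ is backward, then $SW_X(K)$ is the usual small perturbation invariant.

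Let $\B(X)$ be the set of classes with $SW_X(K)\neq0$. It is finite if $b_2^+>1$. If $b_2^+=1$, only finitely many of its elements have $K\cdot[\omega]<0$.

\begin{thm}\label{t:bound}
Let $X$ be a closed oriented smooth 4--manifold with $H_1(X;\Z)=0$ and $b_2^+\geq1$. Let $x\in H^2(X;\R)$ lie in the convex hull of $\B(X)$; if $b_2^+=1$, assume also that $x$ is backward. Then
\[
x^2\leq 5b_2^+(X)+4 .
\]
\end{thm}

The proof is given in the next two sections. We also need the surgery formula of Morgan, Mrowka and Szab\'o.

\begin{thm}[\cite{MMS}]\label{t:mms}
Let $N$ be a compact oriented 4--manifold with boundary $T^3$ and $b_2^+(N)\geq1$. Let $\spt$ be a spin$^c$ structure on $N$ whose first Chern class vanishes on $\partial N$ and whose extensions to the fillings have formal dimension zero. With suitable homology orientations, the sum of the Seiberg--Witten invariants of $N(\gamma)$ over all extensions of $\spt$ is a linear function of $\gamma\in H_1(\partial N)$. For fillings with $b_2^+=1$ the chamber is determined by one fixed component of the positive cone of $N$.
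\end{thm}

See \cite{Sz,FPS} for its use when $b_2^+=1$. For a filling $X$ of $M$ and $h\in H$, put
\[
\overline{SW}_X(h)=\sum_{K\in I^\perp,\ \bar K=h}SW_X(K).
\]

\begin{prop}\label{p:generic}
Let $X'$ and $X''$ be simply connected fillings of $M$, and assume that $b^+(H)\geq1$. Let $h_1,\dots,h_k\in H$ be classes of square $c$, on each of which $\overline{SW}_{X'}$ or $\overline{SW}_{X''}$ is nonzero. Then there is a filling $Z$ with $H_1(Z;\Z)=0$ such that every $h_j$ is the image of an element of $\B(Z)$ orthogonal to the core tori.
\end{prop}

\begin{proof}
For a spin$^c$ structure $\spt$ on $M$ whose Chern class vanishes on $\partial M$, let $\Sigma_\spt(\gamma)$ be the sum of the invariants of $M(\gamma)$ over all extensions of $\spt$. This sum is finite. Indeed, if $b_2^+(M(\gamma))=1$, then $I=0$ by Lemma~\ref{l:H}, and there are only finitely many extensions.

Write $X'=M(\alpha)$ and $X''=M(\beta)$. For each $j$ there is a $\spt_j$ with rational Chern class $h_j$ such that $\Sigma_{\spt_j}(\alpha)\neq0$ or $\Sigma_{\spt_j}(\beta)\neq0$. By Theorem~\ref{t:mms}, $\Sigma_{\spt_j}$ is linear in each slope, up to sign, when the other slopes are fixed.

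We choose $\gamma_1,\gamma_2,\dots$ in turn, keeping the following two conditions true:
\begin{itemize}
\item $H_1(M(\gamma_1,\dots,\gamma_i,\alpha_{i+1},\dots,\alpha_s);\Z)=0$;
\item each $\Sigma_{\spt_j}$ is nonzero at $(\gamma_1,\dots,\gamma_i,\alpha_{i+1},\dots,\alpha_s)$ or at $(\gamma_1,\dots,\gamma_i,\beta_{i+1},\dots,\beta_s)$.
\end{itemize}
They hold for $i=0$. At each step the second condition asks the new slope to avoid the kernels of finitely many nonzero linear functions, so Lemma~\ref{l:slope} provides it. Take $Z=M(\gamma)$. Every $\spt_j$ has an extension to $Z$ with nonzero invariant.
\end{proof}

Any two characteristic classes of $Z$ are congruent mod 2. Therefore half the sum and half the difference of two of the $h_j$ are images of integral classes, and \emph{any two such half-sums or half-differences have an integer product}. We will use this twice.

Below, $E_1,E_2,\dots$ denote the exceptional classes of a blow-up, and $\xi$ denotes any sum $\pm E_1\pm E_2\pm\cdots$. The blow-up formula \cite{FSblow} says that the invariant of $K+\xi$ equals that of $K$.

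\begin{thm}\label{t:rational}
The manifolds $X_1$ and $X_2$ of Definition~\ref{d:X} are not related by surgery along a link of tori.
\end{thm}

\begin{proof}
Suppose that both are fillings of $M$. We first check that the core tori are rationally trivial in $X_2$. Choose a forward cone, and choose the sign of $K_W$ so that it is forward. Then $-K_W+\xi\in\B(X_2)$ for every $\xi$.

Suppose that $T\subset X_2$ is an essential torus of square zero, oriented so that its class is forward. The adjunction inequality for $b_2^+=1$ \cite{KM,LL} gives $K\cdot T\geq0$ for every $K\in\B(X_2)$. Averaging over $\xi$ we get $K_W\cdot T\leq0$. This is impossible, since $K_W$ is forward with positive square. Hence $b^+(H)=1$. By Lemma~\ref{l:H}, the rational second cohomology of every filling with $b_1=0$ is identified with $H$, and we choose the forward cones compatibly.

Orient $F$ so that it is forward. By \cite{FSknot}, the small perturbation invariant of $E(1)_J$ is, up to sign,
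\[
\frac{\Delta(t^2)-1}{t-t^{-1}}=t^{2g-1}+t^{2g-5}+\cdots,\qquad t=\exp(F),
\]
and it is antisymmetric in $t$. Thus $-(2g-1)F+\xi$ and $-(2g-5)F+\xi$ lie in $\B(X_1)$. Apply Proposition~\ref{p:generic} to these classes and to the classes $-K_W+\xi$. We obtain a filling $Z$ with $H_1(Z;\Z)=0$ and $b_2^+(Z)=1$ for which all of them lie in $\B(Z)$.

Taking half-sums and half-differences shows that $K_W$, $(2g-1)F$ and $2F$ are integral classes of $Z$. So $F$ is integral as well. The product $K_W\cdot F$ is positive, hence at least $1$. The class
\[
x=-\tfrac12\bigl(K_W+(2g-1)F\bigr)
\]
is backward and lies in the convex hull of $\B(Z)$. Since $g\geq10$,
\[
x^2\geq\tfrac14\bigl(1+2(2g-1)\bigr)\geq\tfrac{39}{4}>9 .
\]
This contradicts Theorem~\ref{t:bound}.
\end{proof}

In the second family the tori can be homologically essential, and we have to allow for cancellation in $\overline{SW}$.

\begin{thm}\label{t:three}
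The manifolds $Y_1$ and $Y_2$ of Definition~\ref{d:Y} are not related by surgery along a link of tori.
\end{thm}

\begin{proof}
Suppose that both are fillings of $M$, and let $I_1$ and $I_2$ be the spans of the core tori. By the adjunction inequality \cite{KM}, $\B(Y_j)$ is orthogonal to $I_j$.

The set $\B(Y_2)$ consists of the classes $\pm K_S+\xi$ \cite{W}. They span a nondegenerate subspace, which therefore injects into $H$. So $\overline{SW}_{Y_2}$ is nonzero on each of their images. The class $y=\bar K_S$ is a half-sum of two of these images, and $y^2=1$. In particular $b^+(H)\geq1$.

By \cite{FSknot}, the invariant of $K3_J$ is $\prod_i\Delta(\exp(2T_i))$. The classes $T_i$ and the exceptional classes of $Y_1$ are half-differences of elements of $\B(Y_1)$, so they lie in $I_1^\perp$. The images of the exceptional classes are orthonormal and orthogonal to the $\bar T_i$. Hence $\overline{SW}_{Y_1}(h+\bar\xi)\neq0$ for every $\xi$ and every $h$ in the support of
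\[
\Theta=\prod_{i=1}^3\Delta(\exp(2\bar T_i))\in\Z[H].
\]
Let $Z$ be the filling given by Proposition~\ref{p:generic} for all these classes of $Y_1$ and $Y_2$. It has $b_2^+(Z)=3$.

The $\bar T_i$ span an isotropic subspace of dimension at least $3-\dim I_1=b^+(H)$. The orthogonal complement of such a subspace is negative semidefinite, so the rational numbers $a_i=y\cdot\bar T_i$ are not all zero. Let $a$ be the smallest nonzero $|a_i|$.

Substituting $\exp(h)\mapsto s^{\,y\cdot h}$ turns $\Theta$ into $\prod_i\Delta(s^{2|a_i|})$, where a factor with $a_i=0$ equals $\Delta(1)=1$. The highest exponent of this product is $2g\sum|a_i|$, with coefficient $1$. The exponent smaller by $2a$ has coefficient $-\#\{i:|a_i|=a\}$, which is nonzero. So the support of $\Theta$ contains classes $h$ and $h'$ with
\[
y\cdot h=2g\sum|a_i|,\qquad y\cdot\tfrac12(h-h')=a .
\]
The second equation shows that $a$ is an integer, and then the first gives $y\cdot h\geq2g$.

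Now $\frac12(y+h)$ is the image of a class $x$ in the convex hull of $\B(Z)$ orthogonal to the core tori. Since $h^2=0$ and $g\geq19$,
\[
x^2\geq\tfrac14(1+4g)>19 .
\]
This contradicts Theorem~\ref{t:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Theorem~\ref{t:rational}, with $W$ the manifold of \cite{SS}, and Theorem~\ref{t:three}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:disjoint}]
The manifold $E(1)_J$ is obtained from $\cp\#9\cpb$ by surgery along a link of null-homologous tori \cite{FSknot}. By \cite{FSpin}, some manifold $W$ as in Section~\ref{s:top} is obtained from $\cp\#m\cpb$ in the same way. After blowing up, this gives a second link in $\cp\#9\cpb$. If the two links could be made disjoint, then $X_1$ and $X_2$ (with $n=9$) would both be fillings of the exterior of their union.
\end{proof}

\section{The convex hull of the basic classes}\label{s:hull}

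In the rest of the paper $X$ is as in Theorem~\ref{t:bound}, and $\B=\B(X)$. The proof of the following inequality is deferred to Section~\ref{s:app}.

\begin{prop}\label{p:key}
Let $K_1,K_2\in\B$ and $L\in H^2(X;\Z)$. Suppose that there is no nonzero $z\in H^2(X;\Z)$ with
\[
z\cdot(z+L)\geq0,\qquad K_1+2z\in\B,\qquad K_2-2z\in\B .
\]
Then $L\cdot(K_1-K_2)\geq d(K_1)+d(K_2)$.
\end{prop}

Let $P$ be the closed convex hull of $\B$. Call a face of $P$ \emph{negative} if it is a polytope with vertices in $\B$ and the intersection form is negative definite on the vector space parallel to it.

\begin{lem}\label{l:face}
Let $G$ be a negative face. Then $K^2=c$ for every $K\in\B\cap G$, and the two ends of any edge of $G$ differ by twice a class of square $-1$.
\end{lem}

\begin{proof}
Let $K\in\B\cap G$. If $z\neq0$ and both $K\pm2z$ lie in $\B$, then both lie in $G$, and so $z^2<0$. Proposition~\ref{p:key} with $K_1=K_2=K$ and $L=0$ now gives $d(K)\leq0$, that is, $K^2=c$.

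Let $[K,K']$ be an edge of $G$. A line of negative direction meets the quadric $x^2=c$ in at most two points, so $K$ and $K'$ are the only elements of $\B$ on the edge. Write $K-K'=2jD$ with $j>0$ and $D$ primitive, and choose $L$ with $L\cdot D=-1$. If $K+2z$ and $K'-2z$ lie in $\B$, then they lie on the edge, so $z=0$ or $z=-jD$. In the latter case
\[
z\cdot(z+L)=j(jD^2+1).
\]
Unless $j=1$ and $D^2=-1$, this is negative. Proposition~\ref{p:key} would then give $-2j=L\cdot(K-K')\geq0$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bound}]
We first find a class $x_0$ with $x_0^2\geq x^2$ which lies in a negative face $G$ and is orthogonal to the vector space parallel to $G$.

If $b_2^+>1$, then $P$ is a polytope. Among the points where the square is maximal on $P$, choose one, $x_0$, lying in the relative interior of a face $G$ of least dimension. Then $x_0$ is orthogonal to the directions of $G$, and the form is negative semidefinite on them. Moving along a null direction would lead to a maximum in a smaller face. So $G$ is negative.

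Now let $b_2^+=1$. On $\B$ the square is bounded below by $c$, and $K\cdot[\omega]$ is bounded below. Hence for each forward $v$ with $v^2>0$ there are $\delta,C>0$ such that
\begin{equation}\label{e:proper}
y\cdot v\geq\delta|y|-C
\end{equation}
on $\B$, where $|y|$ is a Euclidean norm. By convexity this holds on $P$. So $P$ meets the closed backward cone in a compact set.

We may assume that $x^2>0$. Let $x_0$ maximize the square on this compact set. It is a local maximum of the square on $P$, so it minimizes the product with $v=-x_0$ on $P$. By \eqref{e:proper}, the minimum $m_0$ of $K\cdot v$ on $\B$ is attained on a finite set $\B_0$, and $K\cdot v-m_0\geq\delta'(1+|K|)$ on the rest of $\B$, for some $\delta'>0$. It follows that the face $G$ of $P$ on which $y\cdot v=m_0$ is the convex hull of $\B_0$. It contains $x_0$ and is parallel to a subspace of $x_0^\perp$, so it is negative.

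In both cases Lemma~\ref{l:face} applies to $G$. In a negative definite lattice, two classes of square $-1$ are orthogonal or equal up to sign. So the edge directions of $G$ give an orthonormal basis $e_1,\dots,e_k$ of the space parallel to $G$, and $k\leq b_2^-$.

Let $K$ be a vertex. The edges at $K$ span that space, so for each $i$ one of $K\pm2e_i$ is a vertex too. As all vertices have square $c$, we get $K\cdot e_i=\pm1$. Thus $K=x_0\pm e_1\pm\dots\pm e_k$, and
\[
x_0^2=c+k\leq c+b_2^-=5b_2^++4 .\qedhere
\]
\end{proof}

\section{Appendix: monopoles with two spinors}\label{s:app}

Here we prove Proposition~\ref{p:key}. Put
\[
e=\tfrac12\bigl(d(K_1)+d(K_2)\bigr),\qquad \nu=e-\tfrac12L\cdot(K_1-K_2),
\]
and suppose for a contradiction that the integer $\nu$ is positive. We will construct a space with a circle action whose fixed points are pairs of Seiberg--Witten monopoles, and in which only the pair $(K_1,K_2)$ contributes to the localization formula.

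The use of a circle action on non-abelian monopoles is due to Pidstrigach and Tyurin \cite{PT}, and was developed by Feehan and Leness \cite{FL}. For $U(n)$ monopoles with one spinor see \cite{Ze}. Our equations are the four-dimensional analogue of the vortex equations in \cite{BDW,HT}. With several spinors there is in general no a priori bound \cite{HW}. A large perturbation, of the kind introduced by Taubes \cite{T}, will isolate a compact part of the moduli space. The non-local perturbations below are in the spirit of \cite{Kr}.

\subsection{The equations}
Fix a metric and a nonzero harmonic self-dual form $\omega$. If $b_2^+=1$, choose its sign so that the equations below, for $r$ large, give the chamber of Section~\ref{s:sw}. Let $S_1^\pm$ and $S_2^\pm$ be the spinor bundles of the spin$^c$ structures $K_1-2L$ and $K_2$, with fixed smooth spin$^c$ connections.

A \emph{configuration of level} $\ell\geq0$ is a pair $x=(A,\Phi)$. Here $A$ is a unitary connection on the rank two Hermitian bundle $E$ with $c_1=L$ and $c_2=-\ell$, and $\Phi=(\phi_1,\phi_2)$ with $\phi_i\in\Gamma(S_i^+\otimes E)$. Configurations are of class $L^5_1$, and we divide by the full group of unitary gauge transformations of class $L^5_2$.

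Define $\mu(\Phi)\in\Lambda^+\otimes\mathfrak u(E)$ by $\langle\mu(\Phi),\zeta\rangle=\sum_i\langle\rho(\zeta)\phi_i,\phi_i\rangle$, where $\rho$ is Clifford multiplication. Put
\[
\F(x)=\bigl(D_A\phi_1,\ D_A\phi_2,\ F_A^+-\mu(\Phi)+i(r\omega+\eta)\cdot1\bigr),
\]
where $r$ is large and $\eta$ is a smooth self-dual form with $|\eta|\leq1$. For a real function $f$ the Weitzenb\"ock formula gives the identity of real $L^2$ products
\begin{equation}\label{e:weitz}
\langle D_A\Phi,D_A(f\Phi)\rangle=\langle\nabla_A\Phi,\nabla_A(f\Phi)\rangle+\langle F_A^+,f\mu(\Phi)\rangle+\langle R\Phi,f\Phi\rangle,
\end{equation}
with a fixed endomorphism $R$.

Call $x$ \emph{split} if $E=L_1\oplus L_2$ is a parallel orthogonal sum of line bundles and $\phi_i$ takes values in $S_i^+\otimes L_i$. Writing $c_1(L_1)=L+z$ and $c_1(L_2)=-z$, we find that the level is $z\cdot(z+L)$. For split $x$ the equation $\F(x)=0$ is a pair of Seiberg--Witten equations, for the classes $K_1+2z$ and $K_2-2z$. Let $B_z$ be the product of the two spaces of irreducible configurations modulo gauge, and let $N_z\subset B_z$ be the product of the two moduli spaces.

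At a split configuration with $z=0$ the linearization of $\F$, with gauge fixing, is the sum of a diagonal and an off-diagonal part. The diagonal part has index $2e$. The off-diagonal part consists of the Dirac operators for $K_1-2L$ and $K_2+2L$, together with the anti-self-duality complex twisted by $L$. Half its real index is
\[
\frac{(K_1-2L)^2-\sigma}{8}+\frac{(K_2+2L)^2-\sigma}{8}-L^2-(1+b_2^+)=\nu .
\]
Raising the level by one lowers the real index of the anti-self-duality complex by $8$, and raises that of each Dirac operator by $2$. So the index at level $\ell$ is
\begin{equation}\label{e:index}
2e+2\nu-4\ell .
\end{equation}

\begin{lem}\label{l:gap}
There are $\varepsilon,C_1>0$ such that for all large $r$ the following holds for every configuration, of any level, with $\|\F(x)\|_{L^\infty}\leq1$.
\begin{enumerate}
\item If $\|\Phi\|_{L^2}^2\leq\varepsilon r^2$, then $\|\Phi\|_{L^2}^2+\|F_A^+\|_{L^2}^2\leq C_1r$. Moreover, at some point a component of $\phi_1$ and a component of $\phi_2$ are linearly independent in $E$.
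\item If $x$ is split, then $\|\Phi\|_{L^2}^2\leq\varepsilon r^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta\neq0$ be a self-dual form at a point. It splits each $S_i^+$ into two lines. Then $\Phi$ becomes a pair $\alpha,\beta\in\mathrm{Hom}(\C^2,E)$, whose $i$th columns come from $\phi_i$. Up to constant factors, the component of $\mu(\Phi)$ along $i\theta$ is $\alpha\alpha^*-\beta\beta^*$, and the remaining part is $\alpha\beta^*$. We label the lines so that the first factor is positive.

Suppose that $|\theta|=1$ and $\mu(\Phi)$ is close to $i\theta\cdot1$. Then $\alpha\alpha^*$ is bounded below, so $\alpha^{-1}$ is bounded. Hence $\beta^*=\alpha^{-1}(\alpha\beta^*)$ is bounded, and then so is $\alpha$. By homogeneity there is a $c_0>0$ such that
\begin{equation}\label{e:alg}
|\mu(\Phi)-i\theta\cdot1|\leq c_0|\theta|\quad\Longrightarrow\quad|\Phi|^2\leq C|\theta|\ \text{ and $\alpha$ is invertible.}
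\end{equation}

Put $m=\|\Phi\|^2_{L^2}$. Since $\omega$ is closed and self-dual, $\langle F_A^+,i\omega\cdot1\rangle$ is a constant multiple of $L\cdot[\omega]$. Thus \eqref{e:weitz} with $f=1$, together with the Kato and Sobolev inequalities, gives
\begin{equation}\label{e:energy}
\|\nabla_A\Phi\|_{L^2}^2+\|F_A^+\|_{L^2}^2+\|\Phi\|_{L^4}^2\leq C(m+r),
\end{equation}
with $C$ independent of $r$ and of the level.

Let $\Omega$ be the set where $\omega=0$ or the hypothesis of \eqref{e:alg} fails for $\theta=r\omega$. We have $|\mu(\Phi)-ir\omega\cdot1|\leq|F_A^+|+C$. So for fixed $\delta>0$ and large $r$, every point of $\Omega$ has $|\omega|\leq\delta$ or $|F_A^+|\geq c_0\delta r/2$. If $m\leq\varepsilon r^2$, then \eqref{e:energy} yields
\[
\mathrm{vol}(\Omega)\leq\mathrm{vol}\{|\omega|\leq\delta\}+C\delta^{-2}(\varepsilon+r^{-1}).
\]
The zero set of $\omega$ has measure zero. Choosing first $\delta$, then $\varepsilon$ and then $r$, we can make $\mathrm{vol}(\Omega)$ as small as we like. On the other hand,
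\[
m\leq Cr+\mathrm{vol}(\Omega)^{1/2}\|\Phi\|_{L^4}^2\leq Cr+C\,\mathrm{vol}(\Omega)^{1/2}(m+r).
\]
So $m\leq Cr$. Together with \eqref{e:energy}, and with \eqref{e:alg} at a point outside $\Omega$, this proves (1).

For split $x$ we have $|\Phi|^2\leq C|\mu(\Phi)|$. Hence $m^2\leq C(m+r^2)$ by \eqref{e:energy}, and (2) follows.
\end{proof}

Fix $r$ large, so that in particular $C_1r<\varepsilon r^2$, and choose $\eta$ generic. From now on we consider only classes $z$ with $z\cdot(z+L)\geq0$. By Lemma~\ref{l:gap} no split solution has $\phi_i=0$, so each $N_z$ is a compact regular moduli space. The Chern--Weil formula bounds the curvature of split solutions in $L^2$, so only finitely many $N_z$ are nonempty.

If $N_z$ is nonempty, then $|c_1(L_i)\cdot[\omega]|\leq C\sqrt r$. Thus, when $b_2^+=1$, both factors of $N_z$ are in our chamber. We may take $r$ so large that this is true for $z=0$ in any case. Since $B_z$ has the homology of $\mathbb{CP}^\infty\times\mathbb{CP}^\infty$, the hypothesis of Proposition~\ref{p:key} says that
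\begin{equation}\label{e:null}
[N_z]=0\ \text{ in }H_*(B_z;\Z)\quad\text{for all }z\neq0 .
\end{equation}

\subsection{Perturbations and compactness}
We need perturbations which remain continuous when curvature concentrates. Consider tuples $(y_0,\dots,y_n)$ of points of $X$ in which consecutive points are closer than the injectivity radius. Let $\Pi_A$ denote parallel transport in $E$ from $y_n$ to $y_0$ along the corresponding broken geodesic. For $i\in\{1,2\}$ and a compactly supported continuous function $k(y_0,\dots,y_n)\in(S_i^+)^*_{y_n}$, define a continuous section of $E$ by
\[
\chi(y_0)=\int\bigl(k(y_0,\dots,y_n)\otimes\Pi_A\bigr)\frac{\phi_i(y_n)}{\sqrt{1+|\phi_i(y_n)|^2}}\;dy_1\cdots dy_n .
\]
We say that $\chi$ has \emph{type} $i$. For each $i$ and $n\geq 1$ choose countably many kernels with dense span, scaled so that $\sup|k|\cdot\mathrm{vol}(X)^n\leq2^{-n}$. List all the resulting sections as $\chi_a$, $a\in\mathbb N$. They satisfy $|\chi_a|\leq1$. They are smooth functions of $x$ in the $C^0$ norm, with derivatives bounded uniformly in $a$.

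Let $E^{(i)}$ be the smallest parallel subbundle for which $\phi_i$ takes values in $S_i^+\otimes E^{(i)}$. Its fiber at $y_0$ is spanned by the transports of the components of $\phi_i$ along broken geodesics. Letting $k$ concentrate near one tuple, we see that the $\chi_a$ of type $i$ span every fiber of $E^{(i)}$.

Call $x$ \emph{generating} if $\chi_a\wedge\chi_b\neq0$ for some $a$ of type 1 and $b$ of type 2. Equivalently, both $E^{(i)}$ are nonzero and their sum is $E$. A generating configuration has trivial stabilizer in the gauge group. It is split if and only if all the numbers
\[
m_{ab}=\int_X\langle\chi_a,\chi_b\rangle\qquad(a\text{ of type }1,\ b\text{ of type }2)
\]
vanish, because kernels may be multiplied by functions of $y_0$.

Let $\PP$ be the Banach space of absolutely summable families $p=(h_{ia},\theta_{ab})$, where $h_{ia}\in C^0(S_i^-)$ and $\theta_{ab}\in C^0(\Lambda^+\otimes\C)$. Put
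\[
p(x)=\Bigl(\sum_ah_{1a}\otimes\chi_a,\ \sum_ah_{2a}\otimes\chi_a,\ \sum_{a,b}(\theta_{ab}\otimes\chi_a\chi_b^*)_{\rm skew}\Bigr),
\]
where the last sum is over skew-Hermitian parts. Normalize the norm so that $\|p(x)\|_{L^\infty}\leq\|p\|$. The derivative of $x\mapsto p(x)$ is compact, since $L^5_1$ embeds compactly in $C^0$. If $x$ is generating, finitely many $\chi_a$ span all fibers of $E$, so every continuous section of the target bundle of $\F$ has the form $p(x)$.

The circle acts by $\lambda\cdot(A,\phi_1,\phi_2)=(A,\lambda\phi_1,\phi_2)$, and $\F$ is equivariant. There is an action on $\PP$ making $(p,x)\mapsto p(x)$ equivariant, with weights $0$ and $\pm1$. So $\PP=\PP_0\oplus\PP_1$, where the action on $\PP_0$ is trivial and $\PP_1$ has a complex structure for which the action is scalar multiplication. At a split configuration $\PP_0$ gives the diagonal terms and $\PP_1$ the off-diagonal ones.

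If $\lambda\neq1$ fixes the gauge class of a generating $x$, then a parallel gauge transformation acts by $\lambda$ on $E^{(1)}$ and trivially on $E^{(2)}$. Hence $x$ is split. So the action on the generating classes is free except at the split ones, which are fixed.

\begin{lem}\label{l:compact}
Suppose that $\F(x_n)=p_n(x_n)$, that $p_n\to p$ in $\PP$, and that $\|\Phi_n\|_{L^2}$ is bounded. After passing to a subsequence, the $x_n$ have a constant level $\ell$, and there are a finite set $\Sigma\subset X$ and a solution $x$ of $\F(x)=p(x)$, of level $\ell'\geq\ell$, with the following properties. Up to gauge, $x_n\to x$ in $L^5_1$ on compact subsets of $X-\Sigma$, and each $\chi_a$ converges pointwise there. If $\ell'=\ell$, we can take $\Sigma=\emptyset$.
\end{lem}

\begin{proof}
Both $D_A\Phi$ and $F_A^+-\mu(\Phi)$ are uniformly bounded. Hence $\langle F_A^+,\mu(\Phi)\rangle\geq-C$ pointwise. Taking $f=(1+|\Phi|^2)^j$ in \eqref{e:weitz}, we get
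\[
\int f|\nabla_A\Phi|^2\leq C_j\int(1+|\Phi|^2)^{j+1}.
\]
By the Kato and Sobolev inequalities, $w=(1+|\Phi|^2)^{(j+1)/2}$ satisfies $\|w\|_{L^4}\leq C_j\|w\|_{L^2}$. Iterating from $j=0$ bounds $\Phi_n$, and therefore $F_{A_n}^+$, in $L^q$ for every finite $q$. The formula
\begin{equation}\label{e:cw}
\|F_A^-\|^2_{L^2}-\|F_A^+\|^2_{L^2}=-8\pi^2\bigl(\ell+\tfrac12L^2\bigr)
\end{equation}
then bounds the level and the total energy.

With these bounds Uhlenbeck's compactness argument applies \cite{U1}; see also \cite[Section~4.4]{DK} and \cite{Kr}. Away from a finite set $\Sigma$, where energy concentrates, a subsequence converges up to gauge, locally weakly in $L^5_1$ and locally uniformly. By the removal of singularities for connections of finite energy \cite{U2}, and by elliptic regularity, the limit extends to an $L^5_1$ configuration $x$ on a bundle over $X$ with first Chern class $L$.

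For $y_0\notin\Sigma$ almost every broken geodesic ending at $y_0$ misses $\Sigma$. So $\chi_a(y_0)$ converges, by dominated convergence. Hence $p_n(x_n)\to p(x)$ in $L^5_{\rm loc}(X-\Sigma)$. It follows that $x$ is a solution and that the convergence is strong.

Finally, $\|F^+_{A_n}\|_{L^2}$ converges to $\|F_A^+\|_{L^2}$, while $\|F^-\|_{L^2}$ can only drop in the limit. By \eqref{e:cw} we have $\ell'\geq\ell$, and if equality holds then no energy concentrates.
\end{proof}

\subsection{A finite dimensional thickening}
For a finite dimensional subspace $V_0\subset\PP_0$, let $\widehat N_z$ be the set of pairs $(x,v)\in B_z\times V_0$ with $\F(x)=v(x)$ at which the diagonal linearization, including the variable $v$, is onto. It is an oriented manifold. It contains $N_z$ as the regular fiber over $v=0$.

\begin{lem}\label{l:thick}
For a suitable $V_0$ we have $[N_z]=0$ in $H_*(\widehat N_z;\Z)$ for every $z\neq0$.
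\end{lem}

\begin{proof}
The property survives enlarging $V_0$, so it is enough to treat one $z$. The space
\[
\mathcal U=\{(x,p)\in B_z\times\PP_0:\F(x)=p(x)\}
\]
is a Banach manifold, because the diagonal terms $p(x)$ are dense in $L^5$. The projection $\pi\colon\mathcal U\to\PP_0$ is Fredholm.

By \eqref{e:null}, $N_z$ bounds a chain, which we can choose in the space of smooth configurations. Let $\Gamma$ be a finite complex parametrizing it. Choose finitely many indices such that, for each $i$ and each configuration in the chain, the chosen $\chi_a$ of type $i$ have no common zero. Let $n_i$ be the sum of their squared norms. For a chosen $a$ of type $i$ put
\[
h_{ia}=\frac{\langle D_A\phi_i,\chi_a\rangle_E}{n_i},\qquad
\theta_{aa}=\frac{\F(x)_{ii}}{n_i},
\]
where $\F(x)_{ii}$ is the $i$th diagonal entry of the last component of $\F(x)$. Set all other coefficients equal to zero. This defines a continuous map $p\colon\Gamma\to\PP_0$ which vanishes over $N_z$ and lifts the chain to $\mathcal U$.

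Choose a finite dimensional $V_0'$ to which $\pi$ is transverse along the lifted chain. Then $\mathcal U\to\PP_0/V_0'$ is a submersion near the chain. Approximate $p$ uniformly by a map $p'$ into a finite dimensional space $V_0\supset V_0'$, still vanishing over $N_z$. If the approximation is close enough, the implicit function theorem lifts the linear homotopy from $p$ to $p'$, taken modulo $V_0'$, to a small homotopy in $\mathcal U$ fixing $N_z$. This homotopy moves the chain into $\widehat N_z$.
\end{proof}

Fix such a $V_0$. Since $N_0$ is compact, there is a finite dimensional complex subspace $V_1\subset\PP_1$ which makes the off-diagonal linearization onto along $N_0$. Put $V=V_0\oplus V_1$.

Let $m_1,m_2,\dots$ be a list of the functions $m_{ab}$ and of the complex coordinates on $V_1$. Each has weight one. For an absolutely summable sequence $q=(q_j^0+q_j^1)$ in $\PP_0\oplus\PP_1$, put
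\[
Q(x,v)=\sum_j|m_j|^2\,(q_j^0+m_jq_j^1)\in\PP .
\]
We take $q$ so small that $\|Q(x,0)\|\leq1$. Consider the equivariant equation
\begin{equation}\label{e:thick}
\F(x)=\bigl(v+Q(x,v)\bigr)(x),\qquad v\in V .
\end{equation}

Among solutions with $x$ generating, the fixed points of the circle are those with $x$ split and $v\in V_0$. There $Q$ vanishes to second order. At every other such solution some $m_j$ is nonzero, so varying $q_j$ produces every continuous section of the target. By the Sard--Smale theorem we can choose $q$ so that all these non-fixed solutions are regular. By \eqref{e:index}, those of level $\ell$ form a manifold of dimension $n-4\ell$, where
\[
n=\dim V+2e+2\nu .
\]

Let $\mathcal M$ be the set of gauge classes of all solutions of \eqref{e:thick}, of all levels. We do not record the points where curvature concentrates. Define the distance between $(x,v)$ and $(x',v')$ as $\|v-v'\|$ plus the infimum of
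\[
\|\nabla g\|_{L^2}+\|1-g^*g\|_{L^2}+\|g\Phi-\Phi'\|_{L^2}+\|g^*\Phi'-\Phi\|_{L^2}
\]
over all $g\in L^2_1(\mathrm{Hom}(E,E'))$ of operator norm at most one. Here $\nabla$ is induced by $A$ and $A'$.

Composition of maps gives the triangle inequality. If the infimum is zero, a weak limit of the $g$ is a parallel unitary isomorphism taking $\Phi$ to $\Phi'$. So this is a metric. The convergence in Lemma~\ref{l:compact} implies convergence in the metric, as one sees by cutting off the gauge transformations near $\Sigma$ with functions whose differentials are small in $L^2$.

The lemma applies to solutions of \eqref{e:thick}, once we pass to a subsequence along which $v$ and all the $m_j$ converge. It shows that:
\begin{itemize}
\item the subsets of $\mathcal M$ defined by bounds on $\|v\|$ and $\|\Phi\|_{L^2}$ are compact, so $\mathcal M$ is locally compact;
\item each level carries its usual topology, and the union of the positive levels is closed;
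\item the functions $m_{ab}$ and $\|\chi_a\wedge\chi_b\|_{L^2}$ are continuous.
\end{itemize}
For split solutions the bounds on $F_A^+$ and on the energy give an $L^5$ bound on $F_A$, so no curvature concentrates. Hence, among the generating solutions, the fixed points with a given $z$ form an open and closed subset of the fixed set.

Let $\OO\subset\mathcal M$ be the open invariant set obtained by deleting the following points:
\begin{itemize}
\item the solutions which are not generating;
\item the solutions with $v=0$ and $\|\Phi\|^2_{L^2}\geq\varepsilon r^2$;
\item the fixed points which lie in no $\widehat N_z$;
\item the points of $\widehat N_0$ at which the full linearization is not onto.
\end{itemize}
We keep the name $\widehat N_0$ for what remains of it. The fixed set of $\OO$ is the disjoint union of the $\widehat N_z$.

By Lemma~\ref{l:gap}, the zero set of $v\colon\OO\to V$ consists of all solutions with $v=0$ and $\|\Phi\|_{L^2}^2\leq C_1r$. In particular \emph{this zero set is compact}.

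The non-fixed points of level zero, together with $\widehat N_0$, form a smooth $n$--manifold. It is oriented, since the determinant line of the $U(2)$ anti-self-duality complex is orientable \cite{D} and the Dirac operators are complex linear. The circle acts with weight one on the normal bundle $\mathcal N$ of $\widehat N_0$, which has complex rank $\nu+\dim_\C V_1$.

Along the connected space $B_0$ the linearization is the sum of two Seiberg--Witten linearizations and a complex linear operator. So, up to one overall sign, the orientation induced on $N_0$ is the product of the Seiberg--Witten orientations.

\subsection{Localization}
The last step is the localization argument of \cite{AB}, in a form which needs no description of $\OO$ near the fixed points with $z\neq0$. We use Alexander--Spanier cohomology with rational coefficients. Equivariant groups are computed on $\OO\times_{S^1}S^{2j+1}$ for large $j$, and $u$ denotes the generator of $H^2(BS^1)$.

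Since $v^{-1}(0)$ is compact, the equivariant Thom class of $V$ pulls back to a compactly supported class $\tau$ on $\OO$. Its restriction to $\widehat N_z$ is $\pm u^{\dim_\C V_1}$ times the Poincar\'e dual of $[N_z]$. By Lemma~\ref{l:thick} this vanishes for $z\neq0$.

We need one more class. Fix a connection on the line bundle with Chern class $L$. Because $H^1(X)=0$, there is an identification of $\det E$ with this bundle which puts $\det A$ in Coulomb gauge, and it is unique up to a constant. The family
\[
(2^{-a-b}\chi_a\wedge\chi_b)\qquad(a\text{ of type }1,\ b\text{ of type }2)
\]
is then a nonzero vector in a fixed Hilbert space, defined up to a phase. We obtain a circle invariant map from $\OO$ to the projective space of this Hilbert space.

This map is continuous. In Lemma~\ref{l:compact} the abelian connections $\det A_n$ converge in Coulomb gauge on all of $X$, so the identifications converge on $X-\Sigma$, up to constants and subsequences, to a Coulomb identification for the limit.

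Let $\kappa$ be the pull-back of the hyperplane class. The vector above has degree one in the phase of each of $L_1$ and $L_2$. Hence $\kappa$ restricts on $N_0$ to $\pm(U_1+U_2)$, where $U_1$ and $U_2$ are the usual generators for the two factors of $B_0$.

Since $\nu\geq1$, we can form the compactly supported equivariant class
\[
\Xi=\tau\,\kappa^e\,u^{\nu-1},\qquad\deg\Xi=n-2 .
\]
It restricts to zero on the closed set $\bigcup_{z\neq0}\widehat N_z$. So it comes from a compactly supported class on the complement $\OO'$ of this set.

Replace $\widehat N_0\subset\OO'$ by its normal sphere bundle. The resulting space maps properly onto $\OO'$, and the circle acts freely on it. Let $Y$ be the quotient. Then $\Xi$ gives a class in $H_c^{n-2}(Y)$.

The part $Y^\circ$ of level zero is an open subset of $Y$. It is an oriented $(n-1)$--manifold with boundary $\mathbb P(\mathcal N)$. Its complement is a countable union of compact subsets of manifolds of dimension at most $n-5$, so it has covering dimension at most $n-5$. Therefore $H^{n-2}_c(Y^\circ)\to H^{n-2}_c(Y)$ is onto, and Stokes' theorem on $Y^\circ$ gives
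\[
\int_{\mathbb P(\mathcal N)}\Xi=0 .
\]

On $\mathbb P(\mathcal N)$, however, $\Xi$ equals $\pm u^{\operatorname{rank}\mathcal N-1}$ times the pull-back of the top degree class $\mathrm{PD}[N_0]\,\kappa^e$ of $\widehat N_0$. Integrating over the fibers, we get
\[
\int_{\mathbb P(\mathcal N)}\Xi=\pm\int_{N_0}(U_1+U_2)^e=\pm\binom{e}{d(K_1)/2}\,SW_X(K_1)\,SW_X(K_2)\neq0 .
\]
This contradiction proves Proposition~\ref{p:key}. \qed

\end{document}
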